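\documentclass[a4paper,11pt]{amsart}

\usepackage{enumerate, mathrsfs}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[height=22.5cm, width=15.5cm]{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm1}{Main Theorem}
\newtheorem*{thm2}{Theorem 4.1}
\newtheorem*{thm3}{Corollary 4.4}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\SL}{\mathrm{SL}(2,\C)}
\newcommand{\lie}[1]{{\mathfrak{#1}}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\pd}[1]{\frac{\partial}{\partial #1}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

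\title[Stein homogeneous spaces of linear algebraic groups]{Stein homogeneous
spaces of linear algebraic groups: non-affine examples and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
A homogeneous space of a complex reductive group is Stein if and only if it is
affine. We show that this fails for general linear algebraic groups, and that no
effective criterion can replace it. We construct a homogeneous space $G/H$ which
is Stein but not affine. For a suitable group $G$ defined over $\Q$ we prove that
no algorithm decides, given the Lie algebra of a unipotent subgroup $H$, whether
$G/H$ is Stein, or whether it is pseudoconvex. The construction also yields, for
every $n\geq6$, a non-affine algebraic variety which is biholomorphic to $\C^n$.
\end{abstract}

\maketitle

\section{Introduction}

Consider a complex homogeneous manifold $X=G/H$ which is pseudoconvex, i.e.,
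which carries a continuous plurisubharmonic exhaustion function. Building on work
of Hirschowitz~\cite{Hir75}, Gilligan, Miebach and Oeljeklaus~\cite{GMO13} showed
for reductive and for solvable $G$ that $X$ fibers equivariantly over a Stein
homogeneous manifold, with a fiber on which all holomorphic functions are
constant. Gilligan~\cite{Gil17,Gil26} extended this to arbitrary $G$. The study of
pseudoconvex homogeneous manifolds thus leads back to an old problem:
\emph{for which pairs $(G,H)$ is $G/H$ Stein?}

For reductive $G$ the answer is due to Matsushima~\cite{Mat60} and
Onishchik~\cite{On60}: $G/H$ is Stein if and only if $H$ is a reductive algebraic
subgroup, that is, if and only if $G/H$ is an affine variety. For solvable $G$,
Huckleberry and E.~Oeljeklaus~\cite{HO86} proved that holomorphic separability
suffices. Groups of mixed type were studied by Snow~\cite{Sn85} and by
Winkelmann~\cite{Win90}, who related the problem to free unipotent actions on
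$\C^n$. No general criterion has been found, even for algebraic subgroups of
linear algebraic groups. In that setting affineness of $G/H$ has a representation
theoretic characterization~\cite{CPS77}, and the reductive case suggests that
Steinness should be equivalent to it. Varieties which are Stein but not affine
have been known since Serre (see~\cite[Chapter~VI]{Har70}), and Neeman~\cite{Nee88}
gave a quasi-affine one. To our knowledge no such example was known among the
homogeneous spaces of linear algebraic groups.

Our main result shows that this expectation is wrong, and that the problem has no
effective solution.

\begin{thm1}
\begin{enumerate}[(1)]
\item There exist a linear algebraic group $G=\SL\ltimes R$, with $R$ unipotent,
and a unipotent algebraic subgroup $H$ of $G$ such that the eight-dimensional
manifold $G/H$ is Stein but is not an affine variety.
\item For every polynomial $P\in\Q[s,t_1,\dotsc,t_m]$ there exist a connected
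linear algebraic group $G$ and an algebraic family $(H_s)_{s\in\C}$ of unipotent
subgroups of $G$, both defined over $\Q$, such that
\begin{equation*}
G/H_s\text{ is Stein}\iff G/H_s\text{ is pseudoconvex}\iff
P(s,t)\neq0\text{ for all }t\in\Z^m.
\end{equation*}
\item There is a connected linear algebraic group $G$ over $\Q$ for which no
algorithm decides, given a rational basis of the Lie algebra of a unipotent
subgroup $H$, whether $G/H$ is Stein, or whether it is pseudoconvex.
\end{enumerate}
\end{thm1}

For instance, there is a family in which $G/H_s$ is Stein exactly when $s$ is
irrational.

The first step is to translate the problem into a question about linear
differential equations of first order with polynomial coefficients. Part~(1) then
comes from the following explicit statement.

\begin{thm2}
Let $\Delta:=3y_1^2y_2^2-6y_1^3y_3-8x^3y_2^3+18x^3y_1y_2y_3-9x^6y_3^2$ and
\begin{equation*}
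\xi:=x^3\pd{y_1}+y_1\pd{y_2}+y_2\pd{y_3}+x^2\pd{w}+(1-\Delta)\pd{u}.
\end{equation*}
The equation $\xi\sigma=1$ has an entire solution $\sigma$ on $\C^6$, but no
polynomial solution.
\end{thm2}

In other words, the flow of $\xi$ is conjugate to a translation holomorphically
but not algebraically. The first four terms of $\xi$ form the counterexample of
Daigle and Freudenburg~\cite{DF99} to Hilbert's fourteenth problem, and our proof
identifies Serre's example inside it. Theorem~\ref{Thm:Example} has a consequence
which does not involve groups.

\begin{thm3}
For every $n\geq6$ there is a smooth rational quasi-affine variety which is
biholomorphic to $\C^n$ but is not affine.
\end{thm3}

By Ramanujam's theorem~\cite{Ram71} the manifold $\C^2$ has only one algebraic
structure. Contractible non-affine quotients of affine space were constructed
in~\cite{Win90} and~\cite{AD07}; the new feature here is that the quotient is
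Stein. Whether an \emph{affine} variety biholomorphic to $\C^n$ must be isomorphic
to affine space (see~\cite{Zai00}) is a different question, which we do not answer.

The paper is organized as follows. Section~2 associates a homogeneous space with
every triangular action of a vector group. Section~3 contains the criterion for
Steinness on which both constructions rest. In Section~4 we prove
Theorem~\ref{Thm:Example} and part~(1) of the Main Theorem. Section~5 collects
what we need about the monodromy of Fuchsian systems, and the last section uses
it to prove parts~(2) and~(3).

Lie algebras are denoted by the German letters corresponding to their groups, and
$\abs{\cdot}$ is the Euclidean norm. The Fubini-Study form $\omega$ on $\PP_1$ is
normalized by $[g]^*\omega=dd^c\log\abs{g}^2$ for holomorphic maps $g$ to
$\C^2\setminus\{0\}$.

\section{Homogeneous spaces associated with triangular actions}

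Let $V=\C^r$ be a vector group. An algebraic action of $V$ on $\C^N$ is called
\emph{triangular} if its generating vector fields $\xi_1,\dotsc,\xi_r$ satisfy
$\xi_jx_i\in\C[x_1,\dotsc,x_{i-1}]$ for all $i$ and $j$. A \emph{slice} on an
invariant subset $Z$ is a map $\sigma\colon Z\to V$ with
$\sigma(v\cdot z)=\sigma(z)+v$. A holomorphic, resp.\ regular, slice identifies $Z$
with $V\times\sigma^{-1}(0)$ holomorphically, resp.\ algebraically. For $r=1$ a
slice is a solution of $\xi_1\sigma=1$.

We embed $V$ into $S:=\SL^r$ as the group of unipotent upper triangular matrices
and put
\begin{equation*}
X:=S\times_V\C^N.
\end{equation*}
This is the quotient of $S\times\C^N$ by the action
$v\cdot(g,x)=(gv^{-1},v\cdot x)$. It is a Zariski locally trivial bundle with fiber
$\C^N$ over $S/V\simeq(\C^2\setminus\{0\})^r$, hence a smooth variety of dimension
$N+2r$. The next two propositions are a variant of the connection between
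homogeneous spaces and triangular actions used in~\cite{Win90}.

\begin{prop}\label{Prop:Homogeneous}
Suppose given a family of triangular actions of $V$ on $\C^N$ depending
polynomially on $s\in\C$, and let $X_s$ be the associated varieties. Then there are
a linear algebraic group $G=S\ltimes R$, with $R$ unipotent, and an algebraic family
of unipotent subgroups $H_s$ of $G$ such that $X_s\simeq G/H_s$. If the actions are
defined over $\Q$, then so are $G$ and the family $(H_s)$.
\end{prop}

\begin{proof}
We view the family as one action on $\C\times\C^N$. Give $s$ the weight $1$, and
choose successively positive integer weights for $x_1,\dotsc,x_N$ such that the
weight of $x_i$ exceeds the weighted degree of every $\xi_jx_i$. Let $U$ be the
group of automorphisms of $\C\times\C^N$ which fix $s$ and add to each $x_i$ a
polynomial of weighted degree less than the weight of $x_i$. This is a unipotent
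algebraic group. It contains the translations of $\C^N$, and $V$ acts through a
homomorphism $V\to U$.

Consider the space $\mathscr{S}$ of regular maps $\eta\colon S\to\lie{u}$ with
$\eta(gv^{-1})=\Ad(v)\eta(g)$ for all $v\in V$. With the pointwise bracket it is a
nilpotent Lie algebra, on which $S$ acts locally finitely by left translations. It
is the space of sections of the vector bundle $S\times_V\lie{u}$ over $S/V$. Since
$S/V$ is quasi-affine, this bundle is globally generated, so evaluation at $e\in S$
maps $\mathscr{S}$ onto $\lie{u}$. Choose a finite-dimensional $S$-stable subspace
which maps onto $\lie{u}$. By nilpotency it generates a finite-dimensional
$S$-stable subalgebra $\lie{r}$. The unipotent group $R$ with Lie algebra $\lie{r}$
acts on $S\times(\C\times\C^N)$ by
\begin{equation*}
\exp(\eta)\cdot(g,z):=\bigl(g,\exp(\eta(g))\cdot z\bigr),
\end{equation*}
and this action commutes with that of $V$. Together with the left translations we
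obtain an algebraic action of $G=S\ltimes R$ on $S\times_V(\C\times\C^N)$ which
preserves every $X_s$.

The group $S$ is transitive on $S/V$, and $R$ acts on the fiber over $eV$ through
its surjection onto $U$. Hence $G$ is transitive on $X_s$. The isotropy group $H_s$
of $[e,0]\in X_s$ lies in $V\ltimes R$ and is therefore unipotent. Its Lie algebra
is the kernel of the surjection $\lie{g}\to T_{[e,0]}X_s$, which is given by a
matrix with entries polynomial in $s$. All choices can be made over $\Q$ if the
actions are defined over $\Q$.
\end{proof}

\begin{prop}\label{Prop:Slice}
The variety $X$ is Stein, resp.\ affine, if and only if there is a holomorphic,
resp.\ regular, slice on $\C^N$. Moreover, $X$ is Stein if and only if it is
pseudoconvex.
\end{prop}

\begin{proof}
A slice $\sigma$ yields $X\simeq S\times\sigma^{-1}(0)$. Conversely, if $X$ is Stein,
resp.\ affine, then $H^1(X,\OO)=0$ in the respective category, and the principal
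$V$-bundle $S\times\C^N\to X$ is trivial. So there is a holomorphic, resp.\ regular,
slice $\tau\colon S\times\C^N\to V$. Its average
$(g,x)\mapsto\int_K\tau(kg,x)\,dk$ over $K=\mathrm{SU}(2)^r$ is a slice of the same
kind. It is invariant under $K$, hence under $S$, and thus is a slice on $\C^N$.

A homogeneous space with unipotent isotropy is quasi-affine. Therefore $X$ carries
a non-negative strictly plurisubharmonic function. Adding it to a continuous
plurisubharmonic exhaustion gives a strictly plurisubharmonic one, and a manifold
with such an exhaustion is Stein~\cite{Nar62}.
\end{proof}

\section{Existence of holomorphic slices}

In this section we modify a given action so that only its behavior near a
prescribed invariant subvariety matters. We begin with the construction of the
orbit space.

\begin{lem}\label{Lem:Quotient}
Let $V$ act algebraically on $\C^N$. Let $e=(e_1,\dotsc,e_n)$ be invariant
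polynomials without common zero such that there is a regular slice on each set
$\{e_i\neq0\}$. Then the following hold.
\begin{enumerate}[(1)]
\item The orbit space $Y$ is a smooth quasi-affine variety, and $\C^N\to Y$ is an
algebraic principal $V$-bundle.
\item $Y$ is Stein, resp.\ affine, if and only if there is a holomorphic, resp.\
regular, slice on $\C^N$.
\item There is a smooth strictly plurisubharmonic function $\psi\geq0$ on $Y$ such
that the set $\{\psi\leq C,\ \abs{e}\geq\varepsilon\}$ is compact for all
$C,\varepsilon>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I$ be the algebra of invariant polynomials. The slice $\sigma_i$ on
$\{e_i\neq0\}$ identifies $I[1/e_i]$ with the coordinate ring of the smooth affine
variety $\sigma_i^{-1}(0)$. Choose $F_1,\dotsc,F_q\in I$, among them all $e_i$, such
that $I_0:=\C[F_1,\dotsc,F_q]$ satisfies $I_0[1/e_i]=I[1/e_i]$ for every $i$. Then
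$Y$ is the union of the open subsets $Y_i=\{e_i\neq0\}$ of
$\operatorname{Spec}I_0$, and the quotient map is trivial over each of them. This
proves~(1), and~(2) follows from the vanishing of $H^1(Y,\OO)$ as before. The map
$(F,1/e_i)$ is a closed embedding of $Y_i$, so $\psi:=\abs{F}^2$ has the properties
stated in~(3).
\end{proof}

Now let $V$ act triangularly on $\C^N$, let $p\colon\C^N\to\C^k$ be an invariant
polynomial map, and let $B\subset\C^k$ be the zero set of a polynomial map
$h=(h_1,\dotsc,h_l)$. The \emph{extended action} on $\C^N\times V^l$ is
\begin{equation}\label{Eqn:Extended}
v\cdot(x,u_1,\dotsc,u_l):=
\bigl(v\cdot x,\ u_1+h_1(p(x))v,\ \dotsc,\ u_l+h_l(p(x))v\bigr).
\end{equation}
It is again triangular. On $\{h_i\circ p\neq0\}$ it has the regular slice
$u_i/(h_i\circ p)$. On the other hand, $p^{-1}(B)\times\{0\}$ is invariant, so every
slice for the extended action restricts to a slice on $p^{-1}(B)$.

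\begin{ex}
This way of extending an action goes back to Winkelmann~\cite{Win90}. Let $\C$ act
on the space of $2\times2$ matrices by adding multiples of the first column to the
second, and take $p=\det$ and $B=\{1\}$. Since $p^{-1}(B)/\C=\C^2\setminus\{0\}$ is
not Stein, the extended action on $\C^5$ is free but has no holomorphic slice.
\end{ex}

Our criterion goes in the opposite direction.

\begin{thm}\label{Thm:Criterion}
Let $g=(g_1,\dotsc,g_d)$ be invariant polynomials on $\C^N$ such that there is a
regular slice on each set $\{g_i\neq0\}$. Suppose that every compact subset of $B$
has an open neighborhood $\Omega$ in $\C^k$ with the following property: $g$ has no
zero on $p^{-1}(\Omega)$, and there is an invariant continuous plurisubharmonic
function $\varphi$ on $p^{-1}(\Omega)$ with
\begin{equation*}
\varphi\geq-\log\abs{g}^2.
\end{equation*}
Then the extended action~\eqref{Eqn:Extended} has a holomorphic slice on
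$\C^N\times V^l$.
\end{thm}

\begin{proof}
We write $h$ for $h\circ p$ as well. Lemma~\ref{Lem:Quotient} applies to the
extended action with $e=(g,h)$. Let $Y$ and $\psi$ be as in that lemma; we must show
that $Y$ is Stein. The functions $p$, $g$, $h$ and $\varphi$ descend to $Y$.

Fix $\varrho>0$ and set $Y_\varrho:=\{\abs{p}<\varrho\}\subset Y$. Choose $\Omega$ and
$\varphi$ for the intersection of $B$ with the closed ball of radius $\varrho$. There
is $\delta>0$ such that all points of this ball where $\abs{h}\leq2\delta$ lie in
$\Omega$. On the closed subset
\begin{equation*}
\Sigma:=\bigl\{\abs{p}\leq\varrho,\ \delta\leq\abs{h}\leq2\delta\bigr\}
\end{equation*}
of $Y$ the function $\varphi$ is continuous and $\psi$ is proper. Hence there is a
convex increasing function $\chi\geq0$ such that $\chi\circ\psi>\varphi$ on $\Sigma$.
It follows that
\begin{equation*}
\rho:=\begin{cases}
\max(\varphi,\chi\circ\psi)&\text{where }\abs{h}<2\delta,\\
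\chi\circ\psi&\text{where }\abs{h}>\delta,
\end{cases}
\end{equation*}
is a well-defined, non-negative, continuous plurisubharmonic function on
$Y_\varrho$. Consider the strictly plurisubharmonic function
\begin{equation*}
\rho+\psi+\frac{1}{\varrho^2-\abs{p}^2}.
\end{equation*}
Where it is at most $C$, we have $\psi\leq C$ and $\abs{p}^2\leq\varrho^2-1/C$, and
either $\abs{h}>\delta$ or $\abs{g}^2\geq e^{-\varphi}\geq e^{-C}$. By
Lemma~\ref{Lem:Quotient}(3) it is an exhaustion. Thus $Y_\varrho$ is
Stein~\cite{Nar62}.

For $\varrho<\varrho'$ the $\OO(Y_{\varrho'})$-hull of a compact subset of $Y_\varrho$
lies in $Y_\varrho$, as one sees by using linear functions of $p$. So $Y_\varrho$ is
Runge in $Y_{\varrho'}$. A manifold exhausted by a sequence of Stein open sets, each
of which is Runge in the next, is Stein~\cite{St56}. Hence $Y$ is Stein.
\end{proof}

\begin{rem}
The patching is in the spirit of Andreotti and Narasimhan~\cite{AN64}. It works
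because $\psi$ is defined on all of $Y$. Being locally Stein over a Stein base is
not sufficient in general, as the examples in~\cite{CL85} and~\cite{KO26} show.
\end{rem}

\section{A Stein homogeneous space which is not affine}

\begin{thm}\label{Thm:Example}
Let $\Delta:=3y_1^2y_2^2-6y_1^3y_3-8x^3y_2^3+18x^3y_1y_2y_3-9x^6y_3^2$ and
\begin{equation*}
\xi:=x^3\pd{y_1}+y_1\pd{y_2}+y_2\pd{y_3}+x^2\pd{w}+(1-\Delta)\pd{u}.
\end{equation*}
The equation $\xi\sigma=1$ has an entire solution $\sigma$ on $\C^6$, but no
polynomial solution.
\end{thm}

We prepare the proof with two lemmas. Let $\xi_0$ be the sum of the first four terms
of $\xi$, a triangular vector field on $\C^5$. Put
\begin{align*}
\mu&:=2y_2^2-3y_1y_3, & \nu&:=\xi_0\mu=y_1y_2-3x^3y_3,\\
f_2&:=\xi_0\nu=y_1^2-2x^3y_2, & f_3&:=y_1f_2-x^3\nu.
\end{align*}
Then $\Delta=2f_2\mu-\nu^2$. Since $\xi_0f_2=0$, the polynomials $x$, $f_2$, $f_3$,
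$\Delta$ and $xw-y_1$ are invariant. Every orbit in $\{x\neq0\}$ meets $\{y_1=0\}$,
where
\begin{equation}\label{Eqn:OnSlice}
f_2=-2x^3y_2,\qquad f_3=3x^6y_3,\qquad\Delta=-8x^3y_2^3-9x^6y_3^2.
\end{equation}
This gives the identity
\begin{equation}\label{Eqn:Syzygy}
f_3^2=f_2^3-x^6\Delta.
\end{equation}
The flow of $\xi_0$ commutes with the $\C^*$-action
$(x,y,w)\mapsto(\lambda x,\lambda^3y,\lambda^2w)$, for which $\Delta$ has weight $12$.
In particular $W:=\{\Delta=1\}\subset\C^5$ is smooth. On $W\cap\{x=0\}$ we have
$y_1\neq0$, $f_2=y_1^2$ and $f_3=y_1^3$.

Let $g:=(x^2,f_2)$. Its components have no common zero where $\Delta\neq0$, and
$w/x^2$ and $\nu/f_2$ are regular slices on the complements of their zero sets.

\begin{lem}\label{Lem:Serre}
On $\{\abs{\Delta-1}<1/2\}\subset\C^5$ there is an invariant smooth
plurisubharmonic function $\varphi\geq-\log\abs{g}^2$.
\end{lem}

\begin{proof}
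We first work on $W$. Let $\wp$ be the Weierstrass function with
$\wp'^2=4\wp^3-4$, let $\Lambda$ be its period lattice, and let $\zeta$ be the
associated zeta function, so that $\zeta(z+\gamma)=\zeta(z)+\eta(\gamma)$ for
$\gamma\in\Lambda$. By~\eqref{Eqn:Syzygy} the invariant holomorphic map
$[x^3:xf_2:f_3]\colon W\to\PP_2$ takes its values in the cubic curve uniformized by
$\C/\Lambda$. Thus we have a locally defined holomorphic function $z$ on $W$, unique
modulo $\Lambda$, with
\begin{equation*}
\wp(z)=f_2/x^2\quad\text{and}\quad\wp'(z)=-2f_3/x^3.
\end{equation*}
It takes values in $\Lambda$ precisely where $x=0$. Put
$z^*:=\zeta(z)+(xw-y_1)/x$. Near $\{x=0\}$ we can use $y_1=(f_3+x^3\nu)/f_2$ to write
\begin{equation*}
z^*=\zeta(z)+\frac{\wp'(z)}{2\wp(z)}+w-\frac{x^2\nu}{f_2}.
\end{equation*}
The simple poles of $\zeta$ and $\wp'/2\wp$ at the lattice points cancel, so $z^*$ is
holomorphic there, too. We obtain an invariant holomorphic map
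\begin{equation*}
\Xi=(z,z^*)\colon W\to M:=\C^2\big/\bigl\{(\gamma,\eta(\gamma));\
\gamma\in\Lambda\bigr\}.
\end{equation*}
By Legendre's relation a basis of the subgroup on the right is a complex basis of
$\C^2$. Hence $M\simeq\C^*\times\C^*$ is Stein; this is Serre's example.

We have $[g]=\Phi\circ\Xi$, where $\Phi\colon M\to\PP_1$ is given by $[1:\wp(z)]$.
Composing a strictly plurisubharmonic exhaustion of $M$ with a rapidly increasing
convex function, we find a smooth $\rho\geq0$ on $M$ with
$dd^c\rho\geq\Phi^*\omega$. Then $\varphi_0:=\rho\circ\Xi-\log\abs{g}^2$ is invariant
and plurisubharmonic on $W$, and $\varphi_0\geq-\log\abs{g}^2$.

On $\{\abs{\Delta-1}<1/2\}$ let $\lambda$ be the principal branch of
$\Delta^{-1/12}$. Then $\pi:=(\lambda x,\lambda^3y,\lambda^2w)$ is an equivariant
holomorphic map to $W$. From $g\circ\pi=(\lambda^2x^2,\lambda^6f_2)$ and
$\abs{\lambda}^{12}<2$ we get $\abs{g\circ\pi}^2\leq2\abs{g}^2$. So
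$\varphi:=\varphi_0\circ\pi+\log2$ has the required properties.
\end{proof}

\begin{lem}\label{Lem:NoSlice}
There is no regular function $\sigma$ on $W$ with $\xi_0\sigma=1$.
\end{lem}

\begin{proof}
Give $x,y_1,y_2,y_3,w$ the degrees $1,1,-1,-3,0$. Then $\xi_0$ raises degrees by $2$,
and $f_2$, $f_3$, $\Delta$ have degrees $2$, $3$, $0$. Write $W=W_0\times\C$, where $w$
is the coordinate on the last factor. The algebra $\C[W]=\C[W_0][w]$ is graded.

We claim that an invariant $\beta\in\C[W_0][1/x]$ of degree $0$ with
$x\beta\in\C[W_0]$ is constant. Indeed, $\beta$ is determined by its restriction to
$\{y_1=0\}$, so by~\eqref{Eqn:OnSlice} it is a polynomial in $x^{\pm1}$, $f_2$, $f_3$.
Since it has degree $0$, identity~\eqref{Eqn:Syzygy} allows us to write it as a
linear combination of the functions $f_2^if_3^j/x^{2i+3j}$ with $i\geq0$ and
$j\in\{0,1\}$. The numerators do not vanish on the non-empty set $W_0\cap\{x=0\}$,
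and the exponents $2i+3j$ are pairwise distinct and different from $1$. As $x\beta$
is regular, only the constant term can occur.

Now suppose that $\xi_0\sigma=1$. We may assume that $\sigma$ is homogeneous of
degree $-2$. Then $\phi:=x^2\sigma-w$ is invariant of degree $0$. Write
$\phi=\sum_{j=0}^d\phi_jw^j$ with $\phi_j\in\C[W_0]$ and $\phi_d\neq0$. Since $\phi=-w$
on $\{x=0\}$, we have $d\geq1$. Comparing coefficients in $\xi_0\phi=0$ yields
\begin{equation*}
\xi_0\phi_d=0\quad\text{and}\quad\xi_0\phi_{d-1}=-d\,x^2\phi_d.
\end{equation*}
By the claim $\phi_d$ is a non-zero constant. Then
$\beta:=\phi_{d-1}+d\,\phi_d\,y_1/x$ is invariant of degree $0$ and $x\beta$ is regular,
so $\beta$ is constant as well. But $x\beta=d\,\phi_d\,y_1\neq0$ on $\{x=0\}$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Example}]
The flow of $\xi$ is the extended action~\eqref{Eqn:Extended} of the flow of $\xi_0$
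for $p=\Delta$, $B=\{1\}$ and $h\circ p=1-\Delta$. It has a holomorphic slice by
Lemma~\ref{Lem:Serre} and Theorem~\ref{Thm:Criterion}. A regular slice would restrict
to one on $W$, which Lemma~\ref{Lem:NoSlice} excludes.
\end{proof}

Part~(1) of the Main Theorem now follows from Propositions~\ref{Prop:Homogeneous}
and~\ref{Prop:Slice}, applied to $X=\SL\times_\C\C^6$.

\begin{cor}\label{Cor:Exotic}
For every $n\geq6$ there is a smooth rational quasi-affine variety which is
biholomorphic to $\C^n$ but is not affine.
\end{cor}

\begin{proof}
Apply Lemma~\ref{Lem:Quotient} to the flow of $\xi$ with $e=(x^2,f_2,1-\Delta)$. The
orbit space $Y$ is smooth and quasi-affine of dimension five. It is rational, since it
contains $\{x\neq0,\ w=0\}\simeq\C^*\times\C^4$ as an open subset. By
Theorem~\ref{Thm:Example} it is not affine, while $Y\times\C$ is biholomorphic to
$\C^6$. So $Y\times\C^{n-5}$ has the required properties.
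\end{proof}

\begin{rem}
The manifold $X$ is biholomorphic to $\SL\times Y$. Hence $X\times\C$ is a non-affine
homogeneous space of a linear algebraic group which is biholomorphic to the linear
algebraic group $\SL\times\C^6$. A quasi-affine Stein variety with finitely generated
algebra of regular functions is affine~\cite{Nee88}, so $\C[X]$ and $\C[Y]$ are not
finitely generated.
\end{rem}

\section{Fuchsian systems with four singular points}

To make Steinness depend on integrality conditions we replace Serre's example by the
phase space of the sixth Painlev\'e equation. The geometry described in this section
is known; see Arinkin and Lysenko~\cite{AL97} and Inaba, Iwasaki and
Saito~\cite{IIS06}. We prove the two statements we need in a form adapted to
triangular actions.

Let $D(z):=z^3-z$, with zeros $z_1,z_2,z_3$, and let $z_4:=\infty$. Let
$\mathscr{A}\simeq\C^9$ be the space of triples $A=(a,b,c)$ of polynomials
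$a=\sum a_iz^i$, $b=\sum b_iz^i$, $c=\sum c_iz^i$ of degrees at most $2$, $3$, $1$,
respectively. To $A$ we attach the system
\begin{equation}\label{Eqn:System}
D(z)\frac{dy}{dz}=\begin{pmatrix}a&b\\c&-a\end{pmatrix}y.
\end{equation}
Using $(y_1/z,y_2)$ as coordinates near $\infty$, we regard it as a connection on
$\OO(1)\oplus\OO$ over $\PP_1$. The degree bounds say exactly that the pole at $\infty$
is logarithmic. The exponents are $\pm\theta_i$ at $z_i$ for $i\leq3$, and
$\frac12\pm\theta_4$ at $\infty$, where
\begin{equation*}
\theta_i^2=\frac{(a^2+bc)(z_i)}{D'(z_i)^2}\quad(i\leq3),\qquad
\theta_4^2=\bigl(a_2-\tfrac12\bigr)^2+b_3c_1.
\end{equation*}
We put $\kappa:=(\theta_1^2,\dotsc,\theta_4^2)\colon\mathscr{A}\to\C^4$, a polynomial
map.

The automorphisms of $\OO(1)\oplus\OO$ modulo scalars form a group
$\mathscr{G}=\C^*\ltimes\C^2$, which acts on $\mathscr{A}$ and preserves $\kappa$. Here
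$\lambda\in\C^*$ sends $(a,b,c)$ to $(a,\lambda^{-1}b,\lambda c)$, and $\C^2$ is the
space of polynomials $v$ of degree at most $1$, acting by
\begin{equation}\label{Eqn:Gauge}
v\cdot(a,b,c)=(a+vc,\ b-2av-v^2c+Dv',\ c).
\end{equation}
This action is triangular for the order $c,a,b$. It has regular slices on
$\{c_0\neq0\}$ and on $\{c_1\neq0\}$, namely the Taylor polynomial of order one of $a/c$
at $0$ and the polynomial part of $a/c$. Consequently
$Z:=\{c\neq0\}/\mathscr{G}$ is a six-dimensional manifold, and $[c]\colon Z\to\PP_1$ is a
fiber bundle with fiber $\C^5$.

Fix a base point and loops around the $z_i$ such that the monodromy matrices
$M_i\in\SL$ of~\eqref{Eqn:System} satisfy $M_1M_2M_3M_4=1$. They are entire functions of
$A$. The eigenvalues of $M_j$ are $e^{\pm2\pi i\theta_j}$ for $j\leq3$ and
$-e^{\pm2\pi i\theta_4}$ for $j=4$. Thus the monodromy is irreducible whenever
\begin{equation}\label{Eqn:Irreducible}
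\pm\theta_1\pm\theta_2\pm\theta_3\pm\theta_4\notin\tfrac12+\Z
\quad\text{for all choices of signs.}
\end{equation}
In that case $c\neq0$, since otherwise the line $y_2=0$ would be invariant. Let
$\Theta\subset\C^4$ be the open set of those $\kappa$ for which~\eqref{Eqn:Irreducible}
holds and no $2\theta_i$ is an integer.

\begin{lem}\label{Lem:Splitting}
Every logarithmic connection on a holomorphic bundle $E$ of rank two over $\PP_1$,
with poles at $z_1,\dotsc,z_4$, with exponents of the above form and with irreducible
monodromy, is isomorphic to a system~\eqref{Eqn:System}. This system is unique up to
$\mathscr{G}$.
\end{lem}

\begin{proof}
The degree of $E$ is the sum of the exponents, which is $1$. So
$E\simeq\OO(k)\oplus\OO(1-k)$ with $k\geq1$. The connection induces an $\OO$-linear map
from $\OO(k)$ to $\OO(1-k)\otimes\Omega^1(z_1+\dotsb+z_4)\simeq\OO(3-k)$, which is
non-zero by irreducibility. Hence $k=1$. The trace of the connection matrix over $\C$
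is a form which is holomorphic on $\C$ and has at most a simple pole at $\infty$, so it
vanishes. Uniqueness holds by the definition of $\mathscr{G}$.
\end{proof}

Consider the seven traces
\begin{equation*}
T:=\bigl(\tr M_1,\ \tr M_2,\ \tr M_3,\ \tr M_1M_2,\ \tr M_1M_3,\ \tr M_2M_3,\
\tr M_1M_2M_3\bigr).
\end{equation*}
By the theorem of Vogt and Fricke (see~\cite{Gol09}) they map $\SL^3$ onto a closed
hypersurface $\mathscr{C}\subset\C^7$, which is the categorical quotient by
simultaneous conjugation. Irreducible triples are determined up to conjugacy by their
traces, and they are mapped to smooth points of $\mathscr{C}$. We also write $T$ for the
resulting $\mathscr{G}$-invariant entire map $\mathscr{A}\to\C^7$.

\begin{prop}\label{Prop:Generic}
There are a closed complex submanifold $\mathscr{F}$ of $\Theta\times\C^7$ and a
holomorphic map $\Phi\colon\mathscr{F}\to\PP_1$ such that $(\kappa,T)$ maps
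$\kappa^{-1}(\Theta)$ into $\mathscr{F}$ and $[c]=\Phi\circ(\kappa,T)$ on
$\kappa^{-1}(\Theta)$.
\end{prop}

\begin{proof}
Let $\mathscr{F}\subset\Theta\times\mathscr{C}$ be defined by $T_j=2\cos2\pi\theta_j$
for $j\leq3$ and $T_7=-2\cos2\pi\theta_4$. By~\eqref{Eqn:Irreducible} only irreducible
triples occur. Since $2\theta_j\notin\Z$, the function
$\theta_j^2\mapsto\cos2\pi\theta_j$ has non-zero derivative. Thus $\mathscr{F}$ is
locally biholomorphic to the smooth part of $\mathscr{C}$, and so is a six-dimensional
manifold.

A point of $\mathscr{F}$ determines an irreducible local system on
$\PP_1\setminus\{z_1,\dotsc,z_4\}$ together with logarithms of the eigenvalues of its
local monodromies. At each puncture the two eigenvalues are distinct. Therefore the
associated flat bundle has exactly one extension to a logarithmic connection with the
prescribed exponents~\cite{Del70}: in a local coordinate $q$ it is generated by the
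sections $q^{-\alpha}e_\alpha$, where $\alpha$ runs through the two exponents and
$e_\alpha$ is a multivalued flat eigensection. By Lemma~\ref{Lem:Splitting} the
holomorphic map $\kappa^{-1}(\Theta)/\mathscr{G}\to\mathscr{F}$ induced by $(\kappa,T)$
is bijective. Both sides are manifolds of dimension six, so it is biholomorphic. We let
$\Phi$ be its inverse followed by $[c]$.
\end{proof}

At resonant exponents the monodromy no longer determines $[c]$.

\begin{prop}\label{Prop:Resonant}
For every $\theta\in\frac12+\Z$ there is a holomorphic map $\gamma\colon\PP_1\to Z$ such
that $\kappa\circ\gamma\equiv(\theta^2,\frac1{16},\frac1{16},\frac1{16})$ and such that
$[c]\circ\gamma$ is not constant.
\end{prop}

\begin{proof}
We may assume $\theta>0$. Take the irreducible local system with $M_1=-1$ and with $M_2$,
$M_3$ the standard generators of the quaternion group. Then $M_2$, $M_3$, $M_4$ have the
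eigenvalues $\pm i$. We extend the flat bundle over $z_2$, $z_3$, $z_4$ as in the
previous proof, with $\theta_2=\theta_3=\theta_4=\frac14$.

Let $q:=z-z_1$, and let $\ell$ be a line in the two-dimensional space of multivalued flat
sections near $z_1$. Choose a basis $e_1,e_2$ of this space with $e_1\in\ell$. The
sections $q^{-\theta}e_1$ and $q^\theta e_2$ are single-valued, and they generate an
extension over $z_1$ with exponents $\pm\theta$. Since $2\theta$ is a positive integer,
this extension depends only on $\ell$, and it determines $\ell$. We obtain a holomorphic
family of logarithmic connections parametrized by $\ell\in\PP_1$. Its members are
pairwise non-isomorphic, because the automorphisms of the local system are scalars.

By Lemma~\ref{Lem:Splitting} all underlying bundles are isomorphic to
$\OO(1)\oplus\OO$. This bundle is rigid, so the isomorphisms can locally be chosen to
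depend holomorphically on $\ell$. This defines an injective holomorphic map
$\gamma\colon\PP_1\to Z$. Its image cannot lie in a fiber $\C^5$ of $[c]$.
\end{proof}

\section{Steinness and Diophantine equations}

Let $P\in\Q[s,t_1,\dotsc,t_m]$, where we may assume $m\geq1$. The idea is to couple
several Fuchsian systems by letting them share the entry $c$. One non-resonant system
then suffices for Steinness, while an obstruction appears when all systems are resonant.

Let $\C^N$ be the space of tuples
$\bigl(t,c,a^{(1)},b^{(1)},\dotsc,a^{(2m)},b^{(2m)}\bigr)$, where $t\in\C^m$ and
$A^{(j)}:=(a^{(j)},b^{(j)},c)\in\mathscr{A}$. The group $V:=(\C^2)^{2m}$ acts
triangularly on it, the $j$-th factor acting on $A^{(j)}$ by~\eqref{Eqn:Gauge}. There are
regular slices on $\{c_0\neq0\}$ and on $\{c_1\neq0\}$. The map
\begin{equation*}
p:=\bigl(t,\kappa^{(1)},\dotsc,\kappa^{(2m)}\bigr)\colon\C^N\to\C^{9m},\qquad
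\kappa^{(j)}:=\kappa(A^{(j)}),
\end{equation*}
is invariant. For $1\leq j\leq m$ put $\vartheta_j(t):=t_j+\frac12$ and
$\vartheta_{m+j}(t):=t_j^3+\frac12$. For $s\in\C$ let $B_s\subset\C^{9m}$ be defined by
the equations
\begin{equation}\label{Eqn:Bs}
P(s,t)=0,\qquad
\kappa^{(j)}=\bigl(\vartheta_j(t)^2,\tfrac1{16},\tfrac1{16},\tfrac1{16}\bigr)
\quad(1\leq j\leq2m).
\end{equation}
The extended actions~\eqref{Eqn:Extended} associated with these equations form a family
of triangular actions on a fixed affine space $\C^n$. It is polynomial in $s$ and defined
over $\Q$. Let $X_s\simeq G/H_s$ be the homogeneous spaces provided by
Proposition~\ref{Prop:Homogeneous}.

\begin{lem}\label{Lem:Dichotomy}
At every point of $B_s$, either $t\in\Z^m$ or $\kappa^{(j)}\in\Theta$ for some $j$.
Moreover, $c\neq0$ on $p^{-1}(B_s)$.
\end{lem}

\begin{proof}
If $\theta_2=\theta_3=\theta_4=\frac14$, then~\eqref{Eqn:Irreducible} holds unless
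$\theta_1\in\frac14+\frac12\Z$. So if no $\kappa^{(j)}$ lies in $\Theta$, then all
$\vartheta_j(t)$ lie in $\frac14\Z$. This means that $t_j$ and $t_j^3$ lie in $\frac14\Z$
for every $j$, which forces $t_j\in\Z$. In this case $\vartheta_j(t)\in\frac12+\Z$,
and~\eqref{Eqn:Irreducible} holds for every $j$. Thus in both cases one of the systems has
irreducible monodromy, whence $c\neq0$.
\end{proof}

In particular, Lemma~\ref{Lem:Quotient} applies to the extended action for every $s$. We
denote its orbit space, a smooth quasi-affine variety, by $Y_s$.

\begin{thm}\label{Thm:Diophantine}
For $s\in\C$ the following are equivalent.
\begin{enumerate}[(i)]
\item The equation $P(s,t)=0$ has no solution $t\in\Z^m$.
\item The extended action has a holomorphic slice on $\C^n$.
\item The manifold $G/H_s$ is Stein.
\item The manifold $G/H_s$ is pseudoconvex.
\item The variety $Y_s\times V$ is biholomorphic to $\C^n$.
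\end{enumerate}
\end{thm}

\begin{proof}
Statements (ii), (iii) and (iv) are equivalent by Proposition~\ref{Prop:Slice}. A
holomorphic slice gives~(v). Conversely,~(v) implies that $Y_s$ is Stein, which
gives~(ii) by Lemma~\ref{Lem:Quotient}.

Assume~(i). We verify the hypothesis of Theorem~\ref{Thm:Criterion} for $g=(c_0,c_1)$. By
Lemma~\ref{Lem:Dichotomy}, a compact subset of $B_s$ has a compact neighborhood
$K=K_1\cup\dotsb\cup K_{2m}$ in $\C^{9m}$, where $K_j$ is compact and
$\kappa^{(j)}\in\Theta$ on $K_j$. Then $c\neq0$ on $p^{-1}(K)$. The function
\begin{equation*}
\Psi:=\sum_{j=1}^{2m}\Bigl(\abs{\kappa(A^{(j)})}^2+\abs{T(A^{(j)})}^2\Bigr)
\end{equation*}
is smooth, invariant and plurisubharmonic on all of $\C^N$. For $\varrho\geq0$ the map
$(\kappa,T)(A^{(j)})$ sends $p^{-1}(K_j)\cap\{\Psi\leq\varrho\}$ into a compact subset of
the manifold $\mathscr{F}$ of Proposition~\ref{Prop:Generic}. On such a subset
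$\Phi^*\omega$ is bounded by a multiple of the Euclidean K\"ahler form. Pulling this
estimate back for each $j$, we find an increasing function $C$ such that
\begin{equation*}
dd^c\log\abs{g}^2=[c]^*\omega\leq C(\varrho)\,dd^c\Psi
\quad\text{on }p^{-1}(K)\cap\{\Psi\leq\varrho\}.
\end{equation*}
Choose a smooth convex increasing function $\chi\geq0$ on $[0,\infty)$ with
$\chi'\geq C$. Then $\varphi:=\chi\circ\Psi-\log\abs{g}^2$ is invariant and
plurisubharmonic over the interior of $K$, and $\varphi\geq-\log\abs{g}^2$. So
Theorem~\ref{Thm:Criterion} yields~(ii).

Finally, suppose that~(ii) holds and that $P(s,t)=0$ for some $t\in\Z^m$. Let $\beta$ be
the point of $B_s$ determined by $t$. By restriction we get a holomorphic slice $\sigma$ on
$p^{-1}(\beta)$. For each $j$ let $\gamma_j\colon\PP_1\to Z$ be the curve given by
Proposition~\ref{Prop:Resonant} for $\theta=\vartheta_j(t)$. Normalizing a component of the
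fiber product of the non-constant maps $[c]\circ\gamma_j$, we obtain a compact connected
Riemann surface $Q$ and maps $\pi_j\colon Q\to\PP_1$ such that
\begin{equation*}
f:=[c]\circ\gamma_j\circ\pi_j
\end{equation*}
is non-constant and independent of $j$. Let
\begin{equation*}
L^*:=\bigl\{(q,c)\in Q\times(\C^2\setminus\{0\});\ [c]=f(q)\bigr\}
\end{equation*}
be the complement of the zero section in $L:=f^*\OO(-1)$.

For $(q,c)\in L^*$, the elements of the $\mathscr{G}$-orbit $\gamma_j(\pi_j(q))$ whose
third component equals $c$ form a single orbit of the action~\eqref{Eqn:Gauge}. Taken
together for all $j$, these determine a $V$-orbit in $p^{-1}(\beta)$, which locally has a
representative depending holomorphically on $(q,c)$. Choosing in each such orbit the point
where $\sigma=0$, we obtain a holomorphic map
\begin{equation*}
F\colon L^*\to p^{-1}(\beta)\subset\C^N
\end{equation*}
whose $c$-component is $c$. In the Laurent expansion of a holomorphic function on $L^*$
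along the fibers, the term of degree $k$ is a section of $f^*\OO(k)$. It vanishes for
$k<0$, since $f$ is not constant. Hence $F$ extends holomorphically to $L$. The zero section
is then mapped to points of the closed set $p^{-1}(\beta)$ at which $c=0$. This contradicts
Lemma~\ref{Lem:Dichotomy}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Part~(1) was proved in Section~4, and part~(2) is contained in
Theorem~\ref{Thm:Diophantine}. By the theorem of Davis, Putnam, Robinson and
Matiyasevich~\cite{Mt93}, every recursively enumerable subset of $\mathbb{N}$ is of the form
\begin{equation*}
\bigl\{s\in\mathbb{N};\ P(s,t)=0\text{ for some }t\in\Z^m\bigr\}
\end{equation*}
for a polynomial $P$ with integer coefficients. Fix $P$ for which this set is not recursive,
and let $G$ and $(H_s)$ be given by part~(2). A rational basis of $\lie{h}_s$ can be computed
from $s\in\mathbb{N}$, since $\lie{h}_s$ is the kernel of a fixed matrix with entries in
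$\Q[s]$. An algorithm as in part~(3) would therefore decide membership in a non-recursive
set.
\end{proof}

The same argument shows, by Theorem~\ref{Thm:Diophantine}(v), that for a suitable $n$ no
algorithm decides whether a smooth quasi-affine variety defined over $\Q$ is biholomorphic to
$\C^n$.

\begin{rem}
The obstruction persists for discrete isotropy. Let $H\subset G$ be unipotent and defined over
$\Q$, let $\Gamma\subset H(\Q)$ be a lattice in $H(\mathbb{R})$, and let $(Z_j)$ be the
ascending central series of $H$. Each map $G/\Gamma Z_j\to G/\Gamma Z_{j+1}$ is a principal
bundle whose structure group is a power of $\C^*$. The total space of such a bundle is Stein
if and only if its base is~\cite{MM60}. Hence $G/\Gamma$ is Stein if and only if $G/H$ is.
\end{rem}

We close with some sets which occur as the Stein locus of a family of homogeneous spaces.

\begin{ex}
For $P=s-t_1$ the manifold $G/H_s$ is Stein if and only if $s\notin\Z$. For
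\begin{equation*}
P=s\,(1+t_1^2+t_2^2+t_3^2+t_4^2)-t_5
\end{equation*}
it is Stein if and only if $s\notin\Q$, by Lagrange's four-square theorem. In this family both
the Stein and the non-Stein members are dense along the real axis. Finally, since the primes
form a recursively enumerable set, there is a family in which $G/H_s$, for $s\in\mathbb{N}$, is
Stein if and only if $s$ is not a prime number.
\end{ex}

\begin{thebibliography}{GMO13}

\bibitem[AD07]{AD07}
A.~Asok and B.~Doran, \emph{On unipotent quotients and some $\mathbb{A}^1$-contractible smooth
schemes}, Int. Math. Res. Pap. IMRP (2007), no.~2, Art. ID rpm005.

\bibitem[AL97]{AL97}
D.~Arinkin and S.~Lysenko, \emph{On the moduli of $\mathrm{SL}(2)$-bundles with connections on
$\mathbf{P}^1\setminus\{x_1,\dotsc,x_4\}$}, Internat. Math. Res. Notices (1997), no.~19,
983--999.

\bibitem[AN64]{AN64}
A.~Andreotti and R.~Narasimhan, \emph{Oka's Heftungslemma and the Levi problem for complex
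spaces}, Trans. Amer. Math. Soc. \textbf{111} (1964), 345--366.

\bibitem[CL85]{CL85}
G.~C{\oe}ur\'e and J.-J.~Loeb, \emph{A counterexample to the Serre problem with a bounded domain
of $\C^2$ as fiber}, Ann. of Math. (2) \textbf{122} (1985), 329--334.

\bibitem[CPS77]{CPS77}
E.~Cline, B.~Parshall and L.~Scott, \emph{Induced modules and affine quotients}, Math. Ann.
\textbf{230} (1977), 1--14.

\bibitem[Del70]{Del70}
P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes
in Math., vol.~163, Springer, 1970.

\bibitem[DF99]{DF99}
D.~Daigle and G.~Freudenburg, \emph{A counterexample to Hilbert's fourteenth problem in dimension
5}, J. Algebra \textbf{221} (1999), 528--535.

\bibitem[Gil17]{Gil17}
B.~Gilligan, \emph{Levi's problem for pseudoconvex homogeneous manifolds}, Canad. Math. Bull.
\textbf{60} (2017), 736--746; arXiv:1607.04310.

\bibitem[Gil26]{Gil26}
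B.~Gilligan, \emph{The holomorphic reduction of pseudoconvex homogeneous manifolds},
arXiv:2611.24922.

\bibitem[GMO13]{GMO13}
B.~Gilligan, C.~Miebach and K.~Oeljeklaus, \emph{Pseudoconvex domains spread over complex
homogeneous manifolds}, Manuscripta Math. \textbf{142} (2013), 35--59.

\bibitem[Gol09]{Gol09}
W.~M.~Goldman, \emph{Trace coordinates on Fricke spaces of some simple hyperbolic surfaces},
Handbook of Teichm\"uller theory, Vol.~II, Eur. Math. Soc., 2009, 611--684.

\bibitem[Har70]{Har70}
R.~Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math.,
vol.~156, Springer, 1970.

\bibitem[Hir75]{Hir75}
A.~Hirschowitz, \emph{Le probl\`eme de L\'evi pour les espaces homog\`enes}, Bull. Soc. Math.
France \textbf{103} (1975), 191--201.

\bibitem[HO86]{HO86}
A.~T.~Huckleberry and E.~Oeljeklaus, \emph{On holomorphically separable complex solv-manifolds},
Ann. Inst. Fourier (Grenoble) \textbf{36} (1986), no.~3, 57--65.

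\bibitem[IIS06]{IIS06}
M.~Inaba, K.~Iwasaki and M.-H.~Saito, \emph{Moduli of stable parabolic connections,
Riemann-Hilbert correspondence and geometry of Painlev\'e equation of type VI.~I}, Publ. Res.
Inst. Math. Sci. \textbf{42} (2006), 987--1089.

\bibitem[KO26]{KO26}
Y.~Kusakabe and T.~Ohsawa, \emph{Holomorphic interpolation and the Levi problem},
arXiv:2611.10807.

\bibitem[Mat60]{Mat60}
Y.~Matsushima, \emph{Espaces homog\`enes de Stein des groupes de Lie complexes}, Nagoya Math. J.
\textbf{16} (1960), 205--218.

\bibitem[MM60]{MM60}
Y.~Matsushima and A.~Morimoto, \emph{Sur certains espaces fibr\'es holomorphes sur une vari\'et\'e
de Stein}, Bull. Soc. Math. France \textbf{88} (1960), 137--155.

\bibitem[Mt93]{Mt93}
Yu.~V.~Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

\bibitem[Nar62]{Nar62}
R.~Narasimhan, \emph{The Levi problem for complex spaces.~II}, Math. Ann. \textbf{146} (1962),
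195--216.

\bibitem[Nee88]{Nee88}
A.~Neeman, \emph{Steins, affines and Hilbert's fourteenth problem}, Ann. of Math. (2)
\textbf{127} (1988), 229--244.

\bibitem[On60]{On60}
A.~L.~Onishchik, \emph{Complex hulls of compact homogeneous spaces}, Dokl. Akad. Nauk SSSR
\textbf{130} (1960), 726--729.

\bibitem[Ram71]{Ram71}
C.~P.~Ramanujam, \emph{A topological characterisation of the affine plane as an algebraic
variety}, Ann. of Math. (2) \textbf{94} (1971), 69--88.

\bibitem[Sn85]{Sn85}
D.~M.~Snow, \emph{Stein quotients of connected complex Lie groups}, Manuscripta Math. \textbf{50}
(1985), 185--214.

\bibitem[St56]{St56}
K.~Stein, \emph{\"Uberlagerungen holomorph-vollst\"andiger komplexer R\"aume}, Arch. Math.
\textbf{7} (1956), 354--361.

\bibitem[Win90]{Win90}
J.~Winkelmann, \emph{On free holomorphic $\C$-actions on $\C^n$ and homogeneous Stein manifolds},
Math. Ann. \textbf{286} (1990), 593--612.

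\bibitem[Zai00]{Zai00}
M.~Zaidenberg, \emph{Exotic algebraic structures on affine spaces}, St. Petersburg Math. J.
\textbf{11} (2000), 703--760.

\end{thebibliography}

\end{document}
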